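\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\nf}{{\mathfrak n}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Pic}{\operatorname{Pic}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}{Conjecture}
\newtheorem{cited}{Theorem}
\renewcommand{\thecited}{\Alph{cited}}
\numberwithin{equation}{section}

\begin{document}

\title[Logarithmic mixing]{Logarithmic mixing of Heegner points and singular units on curves}
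\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that joint Heegner packets on the square of the modular surface spend a negligible part of their height near any given algebraic curve over $\Qb$. For every polynomial $F$, this determines asymptotically the logarithm of the norm of $F(j,j')$, where $j,j'$ are singular moduli of equal discriminant that are not linked by an isogeny of bounded degree. In particular, the pairs for which $F(j,j')$ is a unit lie on finitely many modular curves. This is the modular analogue of Ih's conjecture for these packets, with no hypothesis on the curve. The main step is an improvement of Liouville's inequality, in which the principal Heegner point, by its closeness to the cusp, serves as a second good approximation.
\end{abstract}

\maketitle

\section{Introduction}

A classical formula of Gross and Zagier \cite{GZ} gives the prime factorization of the norm of a difference of two singular moduli. Nothing of the kind is available when $X-Y$ is replaced by a general polynomial $F(X,Y)$, and even the size of the norm is then unclear. Its logarithm is a sum of $\log|F|$ over a Galois orbit, so one would like to evaluate it by equidistribution, in the manner of Duke's theorem \cite{Du}. But the test function is singular along the curve $F=0$, and one conjugate lying very near that curve could outweigh all the others. We show that this does not happen for the Galois orbits that occur in the mixing conjecture of Michel and Venkatesh \cite{MV}.

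\subsection{Logarithmic mixing}

Let $\cO$ be an order of discriminant $-D$ in an imaginary quadratic field $K$. Put $G=\Pic(\cO)$ and $h=|G|$. A class $t\in G$ determines a Heegner point $z_t$ in the standard fundamental domain $\cF\subset\HH$, and a singular modulus $j_t=j(z_t)$. We write $q(t)$ for the least norm of an invertible integral ideal in the class $t$. The \emph{joint Heegner packet} with shift $s\in G$ consists of the points
\[
P_t=(j_t,j_{st})\in Y(1)^2=\C^2\qquad(t\in G).
\]
Throughout, $q=q(s)$. The mixing conjecture, now a theorem, says that these packets equidistribute as $q\to\infty$. Since $q\le\sqrt D$, the discriminant then grows as well.

Let $F\in\Qb[X,Y]$ be non-constant, of degree $d_1$ in $X$ and $d_2$ in $Y$. Proximity to the curve $F=0$ is measured by the Weil function
\[
\lambda_F(X,Y)=\log^+\frac{\max(1,|X|)^{d_1}\max(1,|Y|)^{d_2}}{|F(X,Y)|}.
\]
The logarithmic height of $j_t$ is asymptotic to $3\log D$. If $F$ has no zero on the packet, Liouville's inequality therefore bounds the mean of $\lambda_F(P_t)$ by $O(\log D)$. This bound is attained when $F(P_t)$ is a unit.

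\begin{theorem}[Main Theorem, first version]\label{thm:main}
For every non-constant $F\in\Qb[X,Y]$ we have
\[
\frac1h\sum_{t\in G}\lambda_F(P_t)=o(\log D)\qquad\text{as }q\to\infty,
\]
uniformly in the field, the order and the shift.
\end{theorem}

The core of the proof is an estimate for each term, for which Liouville's inequality gives only $O(h\log D)$.

\begin{theorem}\label{thm:pointwise}
There is $c=c(F)>0$ such that, for $q$ large enough in terms of $F$, every $t\in G$ satisfies
\[
\lambda_F(P_t)\ll_F\sqrt D\,\Big(q^{-1/2}+\exp\Big(-c\frac{\log D}{\log\log D}\Big)\Big).
\]
\end{theorem}

Two of our inputs are preprints from 2026. These are the zero-free half-plane for Dirichlet $L$-functions \cite{OAI} and Kim's proof of the mixing conjecture \cite{Ki}. Both are stated in \S\ref{sec:cited}. Theorem \ref{thm:pointwise} uses only the first.

\subsection{Logarithmic mixing as integral Andr\'e--Oort}

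By Andr\'e's theorem \cite{An}, a generic special point of $Y(1)^2$ does not lie on a given curve. One expects that it nevertheless meets the curve modulo some prime. For torsion points on abelian varieties the corresponding assertion is a conjecture of Ih \cite{BIR}, and Habegger \cite{Ha1} began the study of the modular case. On $Y(1)^2$, with no finite prime excluded, it takes the following form.

\begin{conj}\label{conj}
For non-constant $F\in\Qb[X,Y]$, the pairs of singular moduli $(j,j')$ such that $F(j,j')$ is an algebraic unit are not Zariski dense.
\end{conj}

We prove this for pairs of equal discriminant. Let $\Phi_n$ be the $n$-th modular polynomial.

\begin{theorem}[Main Theorem, second version]\label{thm:units}
Let $F$ be a non-constant polynomial over a number field $k$, and let $L=kK(j_1)$. As $q\to\infty$, uniformly in $t$,
\[
\frac1{[L:\Q]}\log\big|{\rm N}_{L/\Q}F(j_t,j_{st})\big|=\big(3(d_1+d_2)+o(1)\big)\log D.
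\]
Hence there is $n_0=n_0(F)$ with the following property. If $j,j'$ are singular moduli of equal discriminant and $F(j,j')$ is a unit, then $\Phi_n(j,j')=0$ for some $n\le n_0$.
\end{theorem}

The example $F=\Phi_n+1$ shows that the exceptional curves are needed.

\subsection{Previous results}

For bounded test functions, mixing was proved by Khayutin \cite{Kh} under two splitting conditions and a hypothesis on exceptional zeros. Blomer, Brumley and Khayutin \cite{BBK} obtained it on the discrete spectrum, with a rate, from GRH and the Ramanujan conjecture. Kim \cite{Ki} proved it for all orders. None of these results controls a single point of the packet, and even a power-saving rate would not.

For singular test functions there are two groups of results.

The first concerns one variable. Habegger \cite{Ha1} showed that $j-\alpha$ is a unit only finitely often when $\alpha=0$, and also when $\alpha$ is algebraic but not a singular modulus. Bilu, Habegger and K\"uhne \cite{BHK} showed that $j$ is never a unit. Herrero, Menares and Rivera-Letelier \cite{HMR} treated $S$-units when $\alpha$ is a singular modulus. For general $\alpha$ the closest conjugate is controlled by linear forms in elliptic logarithms. This method needs the target to be a point.

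The second concerns modular curves. Li \cite{Li} proved that $\Phi_n(j,j')$ is never a unit, using formulae of Gross--Zagier type that are particular to these divisors.

Theorem \ref{thm:units} covers all other curves, for instance $X+Y=1$ or $XY=1$. The analogous problem for torsion points of $\mathbb G_m^2$ is, as far as we know, open. Dimitrov and Habegger \cite{DH} solved it for essentially atoral polynomials. We need no condition of that kind.

\subsection{More general formulation, and what remains open}

Theorem \ref{thm:main} extends at once to higher level. Let $X$ be a modular curve and $\mathcal E$ an effective divisor on $X\times X$ over $\Qb$ with no component at the boundary. A Weil function for $\mathcal E$ is $\ll 1+\lambda_F\circ(j\times j)$, where $F$ defines the image of $\mathcal E$. So its mean over any lift of the packet is $o(\log D)$.

We do not prove Conjecture \ref{conj} for unequal discriminants, and we do not treat $S$-units. Theorem \ref{thm:main} comes without a rate, because the result quoted from \cite{Ki} has none.

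\section{Overview of proof}

Let $\cZ\subset\HH^2$ be the preimage of the curve $F=0$, and let $e^{-\Lambda(t)}$ be the distance from $(z_t,z_{st})$ to $\cZ$. After the cusp has been dealt with in \S\ref{sec:cusp}, it remains to bound the mean of $\Lambda(t)$. There are three ranges.

\subsection{The shallow range}
When $\Lambda(t)\ll\log D$, ordinary mixing suffices.

\subsection{The intermediate range}
In \S\ref{sec:count} we count the Heegner points that are much closer to $\cZ$, by the determinant method of Bombieri and Pila \cite{BP}. Such counts near transcendental sets go back to Habegger \cite{Ha2}, whose bound is $D^\varepsilon$. We need a smaller one, and we show that $\Lambda(t)\le\exp(O(\sqrt{\log D}))$ with at most $\exp(O(\sqrt{\log D}))$ exceptions.

\subsection{The deep range}
The difficulty is a single class $t$ with $\Lambda(t)$ as large as $h\log D$. For small $q$ the packet lies on a modular curve of small degree, and linear forms in logarithms apply (\S\ref{sec:end}). For large $q$ we argue as follows (\S\ref{sec:main}).

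The ring class field always contains one approximation of nearly the quality allowed by Liouville's inequality: the principal singular modulus $j_1$ is within about $e^{-\pi\sqrt D}$ of the cusp. We adjoin it as a third coordinate. Then $(j_t,j_{st},j_1)$ is extremely close to $\{F=0\}\times\{\infty\}$, which has codimension \emph{two}.

Next let $N$ be a product of $k$ small split primes. The triple lifts to $X_0(N)^3$ over the same field. There it is close to $W=2^k$ Hecke translates of this subvariety, at $W$ different places. A form vanishing along $W$ divisors needs a degree of order $W$, but in codimension two a degree of order $\sqrt W$ is enough. The product formula turns this into a saving of $\sqrt W$, and $W$ can be as large as $\exp(c\log D/\log\log D)$.

Averaging over $2^k$ translates by split primes also occurs in \cite{Ki}, for a different purpose. Deriving Liouville inequalities from sections with prescribed vanishing is classical; see \cite{MR} for a modern account. We show that our form does not vanish at the triple by the method of Edixhoven \cite{Ed1,Ed2} (\S\ref{sec:zero}).

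\section{Heegner points and their distance to a curve}

\subsection{Notation}

Implied constants, and the constants $C,c>0$, may depend on $F$ and may change from line to line. We assume that $q$, and hence $D$, is large. Heights of algebraic numbers and vectors are absolute and logarithmic. We write $e(z)=e^{2\pi iz}$ and
\[
y_t=\Im z_t=\frac{\sqrt D}{2q(t)},\qquad A_t=\C/(\Z+\Z z_t).
\]
Then $y_t\asymp1+\log^+|j_t|$, and $q(t)z_t$ is an algebraic integer. Distinct points $z_t$ are at distance $\gg D^{-1/2}$ from each other. The $j_t$ are distinct algebraic integers. The group ${\rm Gal}(\Qb/K)$ permutes them transitively through translations of $G$, and complex conjugation sends $j_t$ to $j_{t^{-1}}$.

\subsection{Quoted results}\label{sec:cited}

\begin{cited}[{\cite[Theorem 1.1]{OAI}}]\label{A}
No Dirichlet $L$-function has a zero of real part greater than $7/8$.
\end{cited}

\begin{cited}[{\cite[Theorem 1]{Ki}}]\label{B}
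As $q\to\infty$, the uniform probability measure on the joint Heegner packet converges weakly to the product of the hyperbolic probability measures on $Y(1)^2$. The field and the conductor may both vary.
\end{cited}

\begin{cited}\label{C}
Let $B\ge2$.
\begin{enumerate}
\item If $\alpha\ne j_t$ is algebraic, of degree and height at most $B$, then $\log|j_t-\alpha|\ge-(B\log D)^C$ with $C$ absolute.
\item Fix $\beta\in\C$ with $e(\beta)$ algebraic. Then $\beta$ is rational or transcendental. Moreover $\log|\alpha-\beta|\ge-C_\beta B$ for all $\alpha\ne\beta$ of degree at most $2$ and height at most $B$.
\end{enumerate}
\end{cited}

Part (1) follows from David's bound \cite[Th\'eor\`eme 2.1]{Da}, which is polynomial in all degrees and heights. One applies it to the linear form $\omega_2-z_t\omega_1$ in the periods of an elliptic curve with invariant $\alpha$; compare \cite{Ha1}. Part (2) is the Gelfond--Schneider theorem together with \cite[Theorem 3.1]{Ba}.

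We let $T_n$ be the correspondence on $Y(1)$ given by cyclic isogenies of degree $n$. On a power of $Y(1)$ it denotes the product of these correspondences.

\begin{cited}[{\cite[Theorem 6.1]{Ed1}}]\label{D}
Let $V\subset\C^2$ be an irreducible curve whose two projections are non-constant and of degree at most $E$. Let $n>1$ be square-free, with all prime factors greater than $\max(5,E)$. If $V\subset T_nV$, then $V$ is defined by a modular polynomial.
\end{cited}

\subsection{Consequences of the zero-free half-plane}

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item For $x\ge(\log D)^{20}$ there are $\gg x/\log x$ primes in $[x,2x]$ that split in $K$ and do not divide $D$.
\item $(\log D)^{-2}\ll h/\sqrt D\ll\log D$.
\item $h^{-1}\sum_t\log^+|j_t|=3\log D+O(\log\log D)$. In particular $h^{-1}\sum_ty_t\ll\log D$.
\item $h^{-1}\sum_{y_t\le Y}y_t\ll\log Y$ for $Y\ge2$.
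\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be the quadratic character of $K$. Theorem \ref{A} and the explicit formula give $\sum_{p\le x}\chi(p)\log p\ll x^{7/8}\log^2(Dx)$. This yields (1), as well as $L(1,\chi)\gg1/\log D$ and $L'/L(1,\chi)\ll\log\log D$. Part (2) now follows from the class number formula.

By the Chowla--Selberg formula for orders \cite{NT}, the Faltings height of $A_t$ is
\[
\frac14\log D+\frac12\frac{L'}{L}(1,\chi)+O\Big(1+\sum_{p\mid D}\frac{\log p}p\Big).
\]
The height of $j_t$ is twelve times this, up to an error of the order of its logarithm. This gives (3).

For (4) we may assume $Y\ge e^{10}$. Put $\sigma=1-1/\log Y$. On $\cF$ the Eisenstein series satisfies $E(z,\sigma)=y^\sigma+O(y^{1-\sigma}\log Y)$. Hecke's formula expresses $\sum_tE(z_t,\sigma)$ as a positive multiple of $\zeta(\sigma)L(\sigma,\chi)$. (At a prime dividing the conductor, the correction factor is a quotient of two convergent series with positive terms.) By Theorem \ref{A} this sum is negative. So $M=h^{-1}\sum_ty_t^\sigma$ satisfies $M\ll M^{(1-\sigma)/\sigma}\log Y$ by H\"older's inequality, whence $M\ll\log Y$. Finally $y_t\ll y_t^\sigma$ when $y_t\le Y$.
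\end{proof}

\subsection{Reductions}

We have $\lambda_{F_1F_2}=\lambda_{F_1}+\lambda_{F_2}+O(1)$, and these functions are non-negative. So in Theorems \ref{thm:main} and \ref{thm:pointwise} we may replace $F$ by the product of its conjugates and then factor. From now on $F\in\Z[X,Y]$ is irreducible over $\Q$.

We call $F$ \emph{general} if it involves both variables and is not a multiple of a modular polynomial. In that case no geometric component of $F=0$ is horizontal, vertical or modular. Put
\[
\cZ=\{(\tau_1,\tau_2)\in\HH^2:F(j(\tau_1),j(\tau_2))=0\},\qquad
\Lambda(t)=\log^+\frac1{{\rm dist}((z_t,z_{st}),\cZ)}.
\]
The distance is Euclidean, and a priori the value $\Lambda(t)=\infty$ is allowed. The mean value theorem gives
\begin{equation}\label{eq:mvt}
\log|F(P_t)|\le-\Lambda(t)+O(y_t+y_{st}).
\end{equation}

\begin{lemma}\label{lem:loj}
We have $\lambda_F(P_t)\ll\min(y_t,y_{st})+\Lambda(t)$.
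\end{lemma}

\begin{proof}
If $z\in\cF$ and $|\alpha-j(z)|$ is small, then $\alpha=j(\tau)$ with $|\tau-z|\ll|\alpha-j(z)|^{1/3}$. This proves the lemma when $F$ involves one variable.

Otherwise assume by symmetry that $y_{st}\le y_t$. Regard $F$ as a polynomial in $Y$. Its coefficients, as binary forms of degree $d_1$, have no common zero in $\mathbb P^1$. So some coefficient of $F(j_t,Y)$ is $\gg\max(1,|j_t|)^{d_1}$ in absolute value. Factoring $F(j_t,Y)$ as a binary form of degree $d_2$, we get $\lambda_F(P_t)\ll1+\log(1/\delta)$. Here $\delta$ is the chordal distance from $j_{st}$ to the nearest root $\alpha\in\mathbb P^1(\C)$.

If $\delta\ge ce^{-8\pi y_{st}}$ we are done. If not, then $|\alpha-j_{st}|\ll\delta^{1/2}$, so $\cZ$ has a point within $O(\delta^{1/6})$ of $(z_t,z_{st})$.
\end{proof}

\section{The cusp}\label{sec:cusp}

\subsection{Simultaneous excursions}

\begin{lemma}\label{lem:min}
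We have $\min(y_t,y_{st})\le\sqrt{D/q}$ for all $t$, and
\[
\frac1h\sum_t\min(y_t,y_{st})\ll\Big(q^{-1/3}+\frac1{\log\log D}\Big)\log D.
\]
\end{lemma}

\begin{proof}
The number $q(t)z_t-q(st)z_{st}$ is a rational integer. Removing a common factor, we get $az_t=a'z_{st}+b$ with $\gcd(a,a',b)=1$. Multiplication by $a$ is then a cyclic isogeny $A_t\to A_{st}$ of degree
\[
n=aa'\le q(t)q(st)=\frac D{4y_ty_{st}}.
\]
Its kernel is $A_t[\nf]$ for a primitive invertible ideal $\nf$ of norm $n$ in the class $s^{-1}$. Hence $n\ge q$, which is the first claim.

The subgroup of order $a$ in this kernel is generated by $1/a$. The quotient of $A_t$ by it corresponds to the point $az_t$, whose imaginary part is
\[
ay_t=\sqrt{ny_ty_{st}}\ge\sqrt n\min(y_t,y_{st}).
\]
Now fix $(\nf,a)$, and for every $u\in G$ divide $A_u$ by the subgroup of order $a$ in $A_u[\nf]$. The resulting invariants run equally often through the conjugates of one singular modulus, whose order contains $\cO$. By Lemma \ref{lem:basic}(3), the classes $t$ that lead to $(\nf,a)$ contribute $O(n^{-1/2}\log D)$ to the mean.

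The ideals $\nf$ correspond to the primitive vectors of a reduced binary form of discriminant $-D$ and minimum $q$. Apart from $\pm(1,0)$, there are $O(X/\sqrt D)$ such vectors of norm at most $X$. Let $M$ be the maximum of the divisor function on $[1,D]$. The classes with $\min(y_t,y_{st})>Y$ have $n\le D/Y^2$, so they contribute
\[
\ll(q^{-1/3}+M/Y)\log D.
\]
The others contribute $O(\log Y)$ by Lemma \ref{lem:basic}(4). Take $Y=M\log D$, so that $\log Y\ll\log D/\log\log D$.
\end{proof}

\subsection{Branches at infinity}\label{sec:branches}

From here to the end of \S\ref{sec:smallq} we assume that $F$ is general. Let $\Omega$ be the closed $1/10$-neighbourhood of $\cF$, and let $y_*$ be a large constant.

Expand the branches of $F=0$ over $X=\infty$ in Puiseux series. This shows that the part of $\cZ\cap\Omega^2$ with $\Im\tau_1\ge y_*$ is covered by finitely many graphs
\begin{equation}\label{eq:graph}
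\tau_2=r\tau_1+\beta+f\big(e(\tau_1/\kappa)\big)\qquad(\Im\tau_1\ge y_*-3),
\end{equation}
each contained in $\cZ$. Here $r\ge0$ is rational, $\kappa$ is a positive integer, and $f$ is a convergent power series with $f(0)=0$. If $r=0$ then $j(\beta)$ is algebraic. If $r>0$ then $e(\beta)$ is algebraic. The same holds with the variables exchanged.

We have $f\ne0$. Otherwise $j(\tau)$ and $j(r\tau+\beta)$ would be algebraically dependent. For $r=0$ this gives a horizontal component. For $r>0$ it forces $\beta\in\Q$ (see \cite{An}, or the Ax--Lindemann theorem of \cite{Pi}), and gives a modular component.

\begin{lemma}\label{lem:high}
There is $C_0\ge1$ such that $\min(\Lambda(t),y_t+y_{st})\le(\log D)^{C_0}$ for all $t$.
\end{lemma}

\begin{proof}
By symmetry it suffices to bound $M=\min(\Lambda(t),y_t)$, and we may assume $M$ is large. For one of the graphs \eqref{eq:graph} we have $|z_{st}-rz_t-\beta|\ll e^{-cM}$.

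If $r=0$, then $j_{st}\ne j(\beta)$ because $D$ is large, and we apply Theorem \ref{C}(1). If $r>0$ and $z_{st}-rz_t\ne\beta$, we apply Theorem \ref{C}(2). In the remaining case $\beta$ is algebraic, hence rational. The relation $z_{st}=rz_t+\beta$ then bounds $q$, contrary to our assumption.
\end{proof}

We put $Y_0=(\log D)^{C_0+1}$ and call $t$ \emph{low} if $y_t+y_{st}\le Y_0$.

\section{Counting points near the curve}\label{sec:count}

\begin{prop}\label{prop:count}
There is $C_1>1$ such that, for all integers $2\le d\le\sqrt{\log D}$, the number of low classes $t$ with
\begin{equation}\label{eq:threshold}
\Lambda(t)\ge C_1^d(\log D+y_t+y_{st})
\end{equation}
is at most $C_1^d\,Y_0\,D^{C_1/d}$.
\end{prop}

We use holomorphic charts $\psi\colon\{|w|\le1\}\to\cZ$ with $|\psi'|\ll1$. They are of two kinds.

A \emph{cuspidal chart} parametrizes a graph \eqref{eq:graph} by $\tau_1=\tau_0+w$, where $|\Re\tau_0|\le1$ and $\Im\tau_0\ge y_*$. The variables may also be exchanged. For such a chart we put $y=\Im\tau_0$.

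In addition we fix finitely many local parametrizations to cover the compact part of $\cZ\cap\Omega^2$ where both imaginary parts are at most $y_*$. For these we put $y=1$.

We may choose $O(Y_0)$ charts so that the images of $\{|w|\le1/10\}$ cover the part of $\cZ\cap\Omega^2$ where both imaginary parts are at most $2Y_0$. For a polynomial $R$, let $\|R\|$ be the largest modulus of a coefficient.

\begin{lemma}\label{lem:doubling}
Let $R\in\C[\tau_1,\tau_2]$ have degree at most $d$ and $\|R\|=1$. Let $\psi$ be a chart, and put $M_\rho=\max_{|w|\le\rho}|R(\psi(w))|$. Then
\[
M_1\le\exp(C^d)M_{1/10},\qquad M_{1/10}\ge\exp(-C^dy).
\]
\end{lemma}

\begin{proof}
Let $\psi$ be cuspidal, and put
\[
U(w)=\frac{f(e((\tau_0+w)/\kappa))}{f(e(\tau_0/\kappa))}.
\]
This function has period $\kappa$. As $y_*$ is large, on the strip $|\Im w|\le3$ it is uniformly close to $e(\ell w/\kappa)$, where $\ell\ge1$ is the order of vanishing of $f$. So $U$ is bounded on the strip, and $|U(w)-U(w')|\gg|w-w'|$ on a fixed short interval $[0,c]$.

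An affine substitution gives $R(\psi(w))=\widetilde R(w,U(w))$ with $\deg\widetilde R\le d$. The inverse substitution has coefficients $\ll e^{Cy}$, so $\|\widetilde R\|\ge e^{-Cdy}$.

Consider the points $w=ca/d+\kappa b$ with integers $0\le a,b\le d$. At these points $U$ depends only on $a$. Apply Lagrange interpolation, first in $w$ for each $a$ and then in $U$. It shows that $|R\circ\psi|\ge(Cd)^{-Cd}\|\widetilde R\|$ at one of these points.

On the other hand $|R\circ\psi|\le(Cd)^{Cd}\|\widetilde R\|$ on the rectangle $|\Im w|\le3$, $|\Re w|\le\kappa d+4$. The three circles theorem along a chain of $O(d)$ discs now gives $M_{1/10}\ge\exp(-C^d)\|\widetilde R\|$. Both claims follow.

Now let $\psi$ be one of the fixed charts. Every geometric component of $F=0$ has a branch over $X=\infty$, and $\SL_2(\Z)^2$ permutes transitively the components of $\cZ$ above it. So the component of $\cZ$ containing $\psi$ also contains $\gamma\psi_0$, for a fixed cuspidal chart $\psi_0$ and a fixed $\gamma\in\SL_2(\Z)^2$.

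Clearing denominators in $R\circ\gamma$ gives a polynomial of degree at most $2d$ and norm at least $C^{-d}$. By the first case, $|R|\ge\exp(-C^d)$ somewhere on $\gamma\psi_0$. Join the two charts by a fixed chain of discs in the normalization of the component. On this chain $|R|\le C^d$, and the three circles theorem gives $M_{1/10}\ge\exp(-C^d)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
To each class counted we attach a chart $\psi$ and a point $|w_t|\le1/10$ such that $\psi(w_t)$ is within $e^{-\Lambda(t)}$ of $(z_t,z_{st})$. Cover $\{|w|\le1/10\}$ by $O(\rho^{-2})$ discs of radius $\rho=D^{-40/d}$. It suffices to show that each disc of each chart contains at most $C^d$ of the $w_t$.

There are $\mu=(d+1)(d+2)/2$ monomials of degree at most $d$ in two variables. Evaluate them at $\mu$ points $(z_t,z_{st})$ belonging to one disc, and form the determinant. It lies in $K$ and has a denominator at most $D^{d\mu}$. So it is either zero or at least $D^{-d\mu}$ in absolute value.

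If $C_1$ is large, \eqref{eq:threshold} shows that replacing the points by $\psi(w_t)$ changes the determinant by at most $D^{-2d\mu}$. By divided differences, the new determinant is at most
\[
\mu!\,(CY_0)^{d\mu}(C\rho)^{\mu(\mu-1)/2}\le D^{-2d\mu}.
\]
Here we used $C\rho\le\rho^{1/2}$ and $\mu-1\ge d^2/2$. So all the determinants vanish. Hence one polynomial $R$, of degree at most $d$ and norm $1$, vanishes at all points $(z_t,z_{st})$ belonging to the disc.

For these classes $|R(\psi(w_t))|\le D^de^{-\Lambda(t)}$, and the $w_t$ are at mutual distance $\gg D^{-1/2}$. Suppose there are $J$ of them. Lagrange interpolation with Hermite's remainder gives
\[
M_{1/10}\le2(2/9)^JM_1+JD^{J+d}\max_te^{-\Lambda(t)}.
\]
Take $J=\lceil C^d\rceil$ with $C$ large. By Lemma \ref{lem:doubling} the first term on the right is at most $M_{1/10}/2$. The same lemma and \eqref{eq:threshold} show that the second is less than $M_{1/10}/2$, once $C_1$ is large enough. This is a contradiction.
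\end{proof}

\section{A zero estimate}\label{sec:zero}

\begin{lemma}\label{lem:zero}
For every $\eta>0$ there is $\eta'>0$ such that the following holds for large $D$. Let $t_1,t_2,t_3\in G$ satisfy $q(t_a/t_b)\ge D^\eta$ for $a\ne b$. Then no non-zero polynomial of degree at most $D^{\eta'}$ vanishes at all the points
\[
Q_u=(j_{ut_1},j_{ut_2},j_{ut_3})\qquad(u\in G).
\]
\end{lemma}

\begin{proof}
Call an irreducible variety $V\subset\C^3$ \emph{$E$-rich} if it has degree at most $E$ and contains $Q_u$ for at least $h/E$ classes $u$. Let $E$ be an integer with $D^{\eta'}\le E<\min(D^\eta,h/2)$. We claim that an $E$-rich variety of dimension $1$ or $2$ contains an $E^{20}$-rich variety of smaller dimension.

The lemma follows from this. A polynomial as in the statement gives a $\lceil D^{\eta'}\rceil$-rich surface, and at most two steps lead to a $\lceil D^{\eta'}\rceil^{400}$-rich point. This is impossible for small $\eta'$, because the $Q_u$ are distinct.

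To prove the claim, let $\mathcal U=\{u:Q_u\in V\}$. By Lemma \ref{lem:basic}(1) we can choose $2E$ split primes in $[E^2,2E^2]$ not dividing $D$, and a prime ideal $\mathfrak l$ above each. The sizes of the translates $[\mathfrak l]\,\mathcal U$ add up to at least $2h$. So two translates share at least $h/(2E^2)$ elements. Let $\ell,\ell'$ be the corresponding primes and $n=\ell\ell'$. Then $V\cap T_nV$ contains at least $h/(2E^2)$ of the $Q_u$.

We have $\deg T_nV\ll En^3\ll E^{13}$. If $V\not\subset T_nV$, B\'ezout's theorem shows that some component of the intersection is $E^{20}$-rich. It remains to exclude $V\subset T_nV$.

Suppose first that the projection of $V$ to some pair of coordinates $a,b$ is not dominant. Its image contains two points that differ in both coordinates. So Theorem \ref{D} applies to the closure of the image, which is therefore a modular curve of level at most $E$. This gives $q(t_a/t_b)\le E$, a contradiction.

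Otherwise $V$ is a surface, and its three projections to $\C^2$ have degree at most $E$. Put $\Gamma={\rm PSL}_2(\mathbb F_\ell)\times{\rm PSL}_2(\mathbb F_{\ell'})$, the geometric monodromy group of $Y_0(n)\to Y(1)$. The monodromy group of $Y_0(n)^3$ over $V$ is a subgroup of $\Gamma^3$. Its image in each pair of factors has index at most $E$.

Now $\Gamma^2$ is generated by elements of orders $\ell,\ell'>E$, so it has no proper subgroup of index at most $E$. Hence the monodromy group surjects onto each pair of factors. As $\Gamma$ is perfect, taking commutators shows that it is all of $\Gamma^3$. Thus $T_nV$ is irreducible and equal to $V$. Then $V$ contains a product of three sets with more than $E$ elements each. This is impossible for a surface of degree at most $E$.
\end{proof}

\section{The main estimate for large $q$}\label{sec:main}

\begin{prop}\label{prop:main}
For every $\eta>0$ there is $c>0$ such that, if $q(s),q(t),q(st)\ge D^\eta$, then
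\[
\Lambda(t)\ll\sqrt D\,\exp\Big(-c\frac{\log D}{\log\log D}\Big).
\]
\end{prop}

The proof takes up this section.

\subsection{Parameters}

Let $\eta'\le1/2$ be as in Lemma \ref{lem:zero}. Put $x=(\log D)^{20}$ and $k=\lfloor\eta'\log D/(5\log 2x)\rfloor$. By Lemma \ref{lem:basic}(1) we can choose $k$ split primes in $[x,2x]$ not dividing $D$. Let $N\le D^{\eta'/5}$ be their product, and put
\[
W=2^k,\qquad\nu=[\SL_2(\Z):\Gamma_0(N)],\qquad m=\lfloor\varepsilon\nu/\sqrt W\rfloor,
\]
where $\varepsilon>0$ is a small constant. Then $N\le\nu\le2N$ and $m\ge1$. Also $\log W\gg\log D/\log\log D$.

For a function $f$ on $\HH$ write $f^{(n)}(\tau)=f(n\tau)$. For $n\mid N$ the function $j^{(n)}$ has degree $\nu$ on $X_0(N)$.

\subsection{Integral modular forms}

Let $f$ be a holomorphic form of weight $w$ on $\Gamma_0(N)$ with rational Fourier coefficients. Call $f$ \emph{integral} if all the forms $f|\gamma$, $\gamma\in\SL_2(\Z)$, have algebraic integer coefficients. Let $\|f\|$ be the supremum of all $|f|\gamma|$ on $\Im\tau\ge1/2$.

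For integral $f$, a point $x\in Y_0(N)(\Qb)$ and any place $v$ we have
\begin{equation}\label{eq:size}
\Big|\frac{f^{12}}{\Delta^w}(x)\Big|_v\le\max(1,|j(x)|_v)^w\cdot
\begin{cases}1,&v\nmid\infty,\\ C^w\|f\|^{12},&v\mid\infty.\end{cases}
\end{equation}
At infinite places this follows by evaluating on $\cF$. At finite places it holds because the $i$-th elementary symmetric function of the $\nu$ functions $(f|\gamma)^{12}/\Delta^w$ is a polynomial in $j$ of degree at most $iw$ with integral coefficients.

We use the $\nu^2$ forms of weight $24\nu$
\[
\varphi_{ab}=N^{12\nu}\,j^a\,(j^{(N)})^b\,(\Delta\Delta^{(N)})^\nu\qquad(0\le a,b<\nu).
\]
They are linearly independent, since $j^{(N)}$ has degree $\nu$ over $\C(j)$. Each is a product of $2\nu$ factors $g$ or $N^{12}g^{(N)}$ with $g\in\{E_4^3,\Delta\}$. Moreover
\[
N^{12}g^{(N)}|\gamma=n_1^{12}\,g\Big(\frac{n_1\tau+n_3}{n_2}\Big)
\]
for some integers $n_i$ with $n_1n_2=N$. Hence $\varphi_{ab}$ is integral, and
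\begin{equation}\label{eq:sup}
\big|\varphi_{ab}|\gamma(\tau)\big|\le N^{O(\nu)}\qquad(\Im\tau\ge N^{-2}).
\end{equation}

On forms of weight $w$ let $\cD=N\big(\frac{6}{\pi i}\frac d{d\tau}-wE_2\big)$, a multiple of the Serre derivative. It raises the weight by $2$, commutes with $\SL_2(\Z)$, and preserves integrality. Apply Cauchy's inequality on half-planes that shrink from $\Im\tau\ge1/4$ to $\Im\tau\ge1/2$ in $m$ steps. This gives
\begin{equation}\label{eq:der}
\|\cD^i\varphi_{ab}\|\le N^{O(\nu)}\qquad(0\le i\le m).
\end{equation}

\subsection{The auxiliary form}

For $n\mid N$ let
\[
\cZ_n=\{(\tau_1,\tau_2):(n\tau_1,n\tau_2)\in\cZ\},
\]
and let $Z_n$ be its image in $Y_0(N)^2$. For $\gamma\in\SL_2(\Z)$, let $r_n(\gamma)\le N$ be the order of the pole of $j^{(n)}\circ\gamma$ at $i\infty$, measured in powers of $e(\tau)$. Consider forms
\[
\Psi(\tau_1,\tau_2,\tau_3)=\sum c_{\mathbf a,\mathbf b}\,\varphi_{a_1b_1}(\tau_1)\varphi_{a_2b_2}(\tau_2)\varphi_{a_3b_3}(\tau_3),
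\]
and their expansions in the third variable,
\[
\Psi|(1,1,\gamma)=\sum_{r\ge0}\Psi_{\gamma,r}(\tau_1,\tau_2)\,e(r\tau_3).
\]

\begin{lemma}\label{lem:siegel}
There are integers $c_{\mathbf a,\mathbf b}$, not all zero and of size $N^{O(\nu)}$, such that
\begin{equation}\label{eq:vanish}
\Psi_{\gamma,r}\text{ vanishes to order at least $m$ along }\cZ_n\quad\text{whenever }n\mid N\text{ and }r<m\,r_n(\gamma).
\end{equation}
\end{lemma}

\begin{proof}
\emph{The equations.} Call $X\in\C$ \emph{good} if $X\ne0,1728$ and $F(X,\cdot)$ has $d_2$ distinct roots, none equal to $0$ or $1728$. All but $O(1)$ numbers are good. Choose $C_2\nu$ good integers of size $O(\nu)$, where $C_2$ is a large integer constant. Let $\Sigma_n$ be the set of points $(x_1,x_2)\in Z_n$ for which $j^{(n)}(x_1)$ is one of these integers. Then $|\Sigma_n|\ll\nu^3$.

We claim that a form $g$ on $\Gamma_0(N)^2$ of weights $w_1,w_2\le26\nu$ which vanishes on $\Sigma_n$ vanishes on $Z_n$. Take a geometric component of $Z_n$, and let $\delta$ be the degree of the function $j^{(n)}(x_1)$ on it. The functions $j(x_1)$ and $j(x_2)$ have degree $O(\delta)$ on the component. So $g^{12}/(\Delta^{w_1}\otimes\Delta^{w_2})$ has $O(\nu\delta)$ poles there. It has at least $C_2\nu\delta$ zeros, because the fibres over good numbers are unramified. This proves the claim.

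Let $\cD$ act on $\tau_2$. Since $\tau_1$ is not constant on any component of $\cZ_n$, condition \eqref{eq:vanish} is equivalent to the linear equations
\[
\cD^i\Psi_{\gamma,r}(x_1,x_2)=0\qquad\big(n\mid N,\ \ r<mr_n(\gamma),\ \ 0\le i<m,\ \ (x_1,x_2)\in\Sigma_n\big).
\]
Here we need only one $\gamma$ for each cusp. For each $n$ there are then $m\deg j^{(n)}=m\nu$ pairs $(\gamma,r)$. So the number of equations is
\[
\ll W\cdot m\nu\cdot m\cdot\nu^3\le\varepsilon^2\nu^6.
\]
There are $\nu^6$ unknowns, and we fix $\varepsilon$ so that there are at most $\nu^6/2$ equations.

\emph{Their heights.} The coefficient vector of an equation is the tensor product of three vectors. The first two are $(\varphi_{ab}(x_1))$ and $(\cD^i\varphi_{ab}(x_2))$. The numbers $j^{(n)}(x_1)$ and $j^{(n)}(x_2)$ have height $O(\log N)$. So do $j(x_1)$ and $j(x_2)$, since an isogeny of degree $n$ changes the Faltings height by at most $\frac12\log n$. By \eqref{eq:size} and \eqref{eq:der}, both vectors have projective height $O(\nu\log N)$.

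The third vector consists of the $r$-th Fourier coefficients of the $\varphi_{ab}|\gamma$, where $r<mN$. These are algebraic integers, and their conjugates are the $r$-th coefficients of forms $\varphi_{ab}|\gamma'$. By \eqref{eq:sup} they are at most $N^{O(\nu)}$ in absolute value. Thus every equation has height $O(\nu\log N)$.

\emph{Conclusion.} The forms $\varphi_{ab}$, the curves $Z_n$ and the polar divisors of the $j^{(n)}$ are defined over $\Q$. Hence so is the space of solutions of \eqref{eq:vanish}. It has dimension at least $\nu^6/2$. Its height equals that of the span of the equations, which is $O(\nu^7\log N)$. Siegel's lemma in the form of \cite{BV} gives a non-zero integral solution of height $O(\nu\log N)$.
\end{proof}

\subsection{The product formula}

Fix an ideal $\mathfrak N$ with $\cO/\mathfrak N\simeq\Z/N\Z$. For $u\in G$ put $x_u=(A_u,A_u[\mathfrak N])\in Y_0(N)$. If $\nf\mid\mathfrak N$ has norm $n$, then
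\begin{equation}\label{eq:translate}
j^{(n)}(x_u)=j_{u[\nf]^{-1}}.
\end{equation}
With $\Psi$ as in Lemma \ref{lem:siegel}, define
\[
\xi_u=\frac{\Psi}{(\Delta\otimes\Delta\otimes\Delta)^{2\nu}}\,(x_{ut},x_{ust},x_u).
\]
By \eqref{eq:size} these numbers are algebraic integers. By the theory of complex multiplication, ${\rm Gal}(\Qb/K)$ permutes them transitively.

They are non-zero. Indeed, multiply together the $\nu^3$ translates of $\Psi/(\Delta\otimes\Delta\otimes\Delta)^{2\nu}$ under $\SL_2(\Z)^3$. The result is a non-zero polynomial in $j(\tau_1),j(\tau_2),j(\tau_3)$ of degree at most $6\nu^4\le D^{\eta'}$. If the $\xi_u$ were zero, it would vanish at every $(j_{ut},j_{ust},j_u)$. This contradicts Lemma \ref{lem:zero} for the classes $t,st,1$.

So $\prod_u\xi_u$ is a non-zero integer of $K$, and
\begin{equation}\label{eq:lower}
\sum_{u\in G}\log|\xi_u|\ge0.
\end{equation}
From \eqref{eq:sup} and the size of the $c_{\mathbf a,\mathbf b}$ we get, for every $u$,
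\begin{equation}\label{eq:trivial}
\log|\xi_u|\le C\nu(\log D+y_{ut}+y_{ust}+y_u).
\end{equation}
We now improve this for $W$ classes $u$. We may assume $\Lambda(t)\ge\log D$.

\begin{lemma}\label{lem:gain}
If $u=[\nf]$ with $\nf\mid\mathfrak N$, then
\[
\log|\xi_u|\le C\nu(\log D+y_{ut}+y_{ust}+y_u)-m\min(\Lambda(t),\sqrt D).
\]
\end{lemma}

\begin{proof}
Let $n\le D^{1/10}$ be the norm of $\nf$. Then $q(u)=n$ and $y_u=\sqrt D/(2n)$. Choose $\gamma_1,\gamma_2,\gamma_3\in\SL_2(\Z)$ so that $\gamma_1z_{ut}$, $\gamma_2z_{ust}$, $\gamma_3z_u$ represent $x_{ut}$, $x_{ust}$, $x_u$. Write
\[
S=\Psi|(\gamma_1,\gamma_2,\gamma_3)=\sum_{r\in N^{-1}\Z_{\ge0}}S_r(\tau_1,\tau_2)\,e(r\tau_3).
\]
By \eqref{eq:sup} we have $|S_r|\le N^{O(\nu)}e^{\pi r}$ on $\Im\tau_1,\Im\tau_2\ge1/2$. Since $\log|\Delta(z)|=O(\Im z)$ on $\cF$, it suffices to bound $S(z_{ut},z_{ust},z_u)$.

\emph{The third variable.} We have $j^{(n)}(\gamma_3\tau)=j((n_1\tau+n_3)/n_2)$ with $n_1n_2=n$. By \eqref{eq:translate}, the value at $\tau=z_u$ is the principal singular modulus $j_1$. The argument $(n_1z_u+n_3)/n_2$ has imaginary part at least $\sqrt D/(2n^2)>1$. So this imaginary part equals $y_1=\sqrt D/2$. Therefore $r_n(\gamma_3)=n_1/n_2=n$.

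The terms of $S$ with $r\ge mn$ contribute at most
\[
N^{O(\nu)}\exp\big(-mn(2\pi y_u-\pi)\big)\le N^{O(\nu)}\exp(-m\sqrt D).
\]

\emph{The first two variables.} By \eqref{eq:translate}, the point $(n\gamma_1z_{ut},n\gamma_2z_{ust})$ is $\SL_2(\Z)^2$-equivalent to $(z_t,z_{st})$. So it is at hyperbolic distance $O(e^{-\Lambda(t)})$ from $\cZ$. Hence $(z_{ut},z_{ust})$ is at Euclidean distance $O(\sqrt De^{-\Lambda(t)})$ from a point of $(\gamma_1,\gamma_2)^{-1}\cZ_n$.

For $r<mn$, condition \eqref{eq:vanish} says that $S_r$ vanishes to order at least $m$ at that point. Schwarz's lemma gives
\[
|S_r(z_{ut},z_{ust})|\le N^{O(\nu)}e^{\pi r}\big(C\sqrt De^{-\Lambda(t)}\big)^m.
\]
Multiplying by $e^{-2\pi ry_u}$ and summing over $r<mn$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The $W$ classes $[\nf]$ are distinct, because the numbers $q([\nf])$ are. Insert Lemma \ref{lem:gain} for these classes, and \eqref{eq:trivial} for the others, into \eqref{eq:lower}. By Lemma \ref{lem:basic}(3) we obtain
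\[
Wm\min(\Lambda(t),\sqrt D)\ll\nu h\log D.
\]
Since $m\gg\nu/\sqrt W$ and $h\ll\sqrt D\log D$, this gives
\[
\min(\Lambda(t),\sqrt D)\ll W^{-1/2}\sqrt D(\log D)^2.
\]
The right-hand side is $o(\sqrt D)$, so the minimum is $\Lambda(t)$. The proposition follows from the lower bound for $W$.
\end{proof}

\section{The small $q$ estimate and completion of the proof}\label{sec:end}

\subsection{Small $q$}\label{sec:smallq}

\begin{lemma}\label{lem:smallq}
If $t$ is low and $q\le D^{1/10}$, then $\Lambda(t)\le(q\log D)^C$.
\end{lemma}

\begin{proof}
An ideal of least norm in its class is primitive, so $\Phi_q(P_t)=0$. Let $R\in\Z[X]$ be the resultant of $F$ and $\Phi_q$ with respect to $Y$. It is non-zero because $F$ is general. Write $R=UF+V\Phi_q$ with $U,V\in\Z[X,Y]$. The polynomial $\Phi_q$ has degree and height $O(q^2)$. So $R$ and $U$ have degree and height $O(q^C)$, and $\deg R\ll q^2$.

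In particular $\deg R<h$, so $R(j_t)\ne0$. Theorem \ref{C}(1), applied to the roots of $R$, gives $\log|R(j_t)|\ge-(q\log D)^C$. Also $\log|U(P_t)|\ll q^CY_0$. Since $R(j_t)=U(P_t)F(P_t)$, the lemma follows from \eqref{eq:mvt}.
\end{proof}

Choose $\eta\le1/10$ so small that the lemma gives $\Lambda(t)\le D^{1/4}$ when $q\le D^\eta$. A low class has $q(t),q(st)\ge\sqrt D/(2Y_0)\ge D^\eta$, so Proposition \ref{prop:main} applies to it when $q\ge D^\eta$. Lemma \ref{lem:high} covers the classes that are not low. Hence, for general $F$ and all $t\in G$,
\begin{equation}\label{eq:all}
\Lambda(t)\ll\sqrt D\,\exp\Big(-c\frac{\log D}{\log\log D}\Big).
\end{equation}

\subsection{The remaining curves, and proof of Theorem \ref{thm:pointwise}}\label{sec:special}

Suppose $F$ involves one variable. Then $\Lambda(t)\le(\log D)^C$ for all $t$, by Theorem \ref{C}(1). The spacing of the $z_t$ shows that $\Lambda(t)\le\log D$ with $O(1)$ exceptions.

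Suppose $F=\pm\Phi_n$, so that $q>n$. Then $\cZ$ is a union of graphs of integral matrices $\gamma$ of determinant $n$. If such a graph passes within $1/D$ of $(z_t,z_{st})$, the entries of $\gamma$ are $D^{O(1)}$. So $z_{st}-\gamma z_t$ is a non-zero element of $K$ of height $O(\log D)$. Hence $\Lambda(t)\ll\log D$ for all $t$.

Thus \eqref{eq:all} holds for every $F$. Together with Lemmata \ref{lem:loj} and \ref{lem:min}, it proves Theorem \ref{thm:pointwise}. In particular $F(P_t)\ne0$ when $q$ is large. \qed

\subsection{Proof of Theorem \ref{thm:main}}

By Lemmata \ref{lem:loj} and \ref{lem:min} it suffices to show that $h^{-1}\sum_t\Lambda(t)=o(\log D)$.

Consider the points of $\overline{\cF}{}^2$ within $e^{-B}$ of $\cZ$. Their images form closed subsets of $Y(1)^2$ that decrease to the null set $F=0$ as $B\to\infty$. By Theorem \ref{B}, the proportion of classes with $\Lambda(t)\ge\sqrt{\log D}$ therefore tends to $0$. So for every fixed $A$,
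\begin{equation}\label{eq:shallow}
\frac1h\sum_t\min(\Lambda(t),A\log D)=o(\log D).
\end{equation}
In view of \S\ref{sec:special}, this finishes the proof unless $F$ is general.

Let $F$ be general. Fix an integer $d_0\ge5C_1$, and put $d_*=\lfloor\sqrt{\log D}\rfloor$. We divide $G$ into four parts.
\begin{enumerate}
\item \emph{Classes that are not low.} By Lemma \ref{lem:basic}(3) their proportion is $O(\log D/Y_0)$. By Lemma \ref{lem:high} they contribute $O(1)$ to the mean.

\item \emph{Low classes for which \eqref{eq:threshold} fails with $d=d_0$.} By \eqref{eq:shallow} and Lemma \ref{lem:basic}(4) they contribute $o(\log D)+O(\log Y_0)$.

\item \emph{Other low classes for which \eqref{eq:threshold} fails with $d=d_*$.} Proposition \ref{prop:count} with $d=d_0$ shows that there are $O(D^{1/4})$ of them. Each has $\Lambda(t)=D^{o(1)}$. By Lemma \ref{lem:basic}(2) they contribute $o(1)$.

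\item \emph{The rest.} Proposition \ref{prop:count} with $d=d_*$ shows that there are at most $\exp(C\sqrt{\log D})$ of them. By \eqref{eq:all} and Lemma \ref{lem:basic}(2) they contribute
\[
\ll(\log D)^2\exp\Big(C\sqrt{\log D}-c\frac{\log D}{\log\log D}\Big)=o(1).
\]
\end{enumerate}
This proves Theorem \ref{thm:main}. \qed

\subsection{Proof of Theorem \ref{thm:units}}

Let $F$ again be any non-constant polynomial over $k$. For each of its finitely many conjugates $F'$ we have
\[
\log|F'(X,Y)|=d_1\log^+|X|+d_2\log^+|Y|-\lambda_{F'}(X,Y)+O(1).
\]
An embedding $L\to\C$ sends $F(j_t,j_{st})$ to $F'(j_u,j_{s^{\pm1}u})$ for some $F'$, $u$ and sign. Each choice arises from $O(1)$ embeddings, and $[L:\Q]\ge2h$. Note also that $q(s^{-1})=q$.

Average the identity over all embeddings. By Theorem \ref{thm:main} the terms $\lambda_{F'}$ contribute $o(\log D)$. By Lemma \ref{lem:basic}(3) the first two terms contribute $3(d_1+d_2)\log D+O(\log\log D)$. This is the asymptotic formula.

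A unit has norm $\pm1$. So if $F(j_t,j_{st})$ is a unit, then $q$ is bounded in terms of $F$. Since $\Phi_q(j_t,j_{st})=0$, the last assertion follows. \qed

\end{document}
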